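\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\dfemph}[1]{\emph{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Mhat}{\widehat{M}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\lk}{lk}

\begin{document}

\title{Area-Preserving Homeomorphisms Resist Distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A group element of infinite order is distorted if its powers are words of sublinear length in some finite set.
We prove that in the group of area-preserving homeomorphisms of a compact surface $S$ that are isotopic to the identity, no element with more than $\chi(S)$ periodic points is distorted.
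For diffeomorphisms, this is due to Polterovich and to Franks and Handel.
The proof passes to an iterate, keeps only a $3$-strand braid of fixed points, and splits into cases according to traces in $\SL_2(\Z)$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}

Let $S$ be a compact connected surface.
Let $\mu$ be a finite Borel measure on $S$ with full support, no atoms, and $\mu(\partial S) = 0$, such as the area of a Riemannian metric.
We write $G = G(S, \mu)$ for the group of homeomorphisms of $S$ that preserve $\mu$ and are isotopic to the identity.

An element $f \in G$ of infinite order is \dfemph{distorted} iff it lies in a finitely generated subgroup of $G$ in which the word length of $f^n$ is $o(n)$.
Our main result is:

\begin{thm}\label{thm:main}
If $f \in G$ has more than $\chi(S)$ periodic points, then $f$ is not distorted.
\end{thm}

The hypothesis is vacuous when $\chi(S) < 0$.
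It asks for one periodic point on the torus, and three on the sphere.

\begin{cor}\label{cor:main}
If $\chi(S) < 0$, then $G$ has no distorted elements.
Neither does the group of area-preserving homeomorphisms of a disk that fix its boundary pointwise.
So in these groups, finitely generated nilpotent subgroups are virtually abelian, and no subgroup is a Baumslag--Solitar group $BS(m, n)$ with $|m| \neq |n|$.
\end{cor}

Theorem \ref{thm:quantitative} gives a stronger statement, in which a whole neighborhood of the identity takes the place of the finite generating set.

We start from the method by which Robitaille and Trinh \cite{rt} detect the entropy of a braid: take a power, delete all but three strands, and test whether the resulting matrix in $\SL_2(\Z)$ has trace larger than $2$ in absolute value.
We apply their test to the periodic orbits of $f$.
If it ever succeeds, then an iterate of $f$ translates along an axis in a hyperbolic graph of arcs.
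If it always fails, then two small disks travel around some annulus at uniformly different speeds.
In both cases, we measure the progress of $f^n$ by arcs that run between disks of definite area.
No element of $G$ can squeeze such a disk into a tiny ball, and this limits the progress that one generator can make, however wild it is.

\subsection{}

Polterovich \cite{polterovich} used Floer theory to show that on a closed oriented surface of genus at least $2$, the identity component of the group of smooth area-preserving diffeomorphisms has no distortion.
Franks and Handel \cite{fh} treated $C^1$ diffeomorphisms of all closed oriented surfaces, with the same exceptions as in Theorem \ref{thm:main}.
Their theorem only needs $f$ to preserve the measure, and not the rest of the group.
Both proofs use the derivatives of the generators.
So do the lower bounds on length that come from averaging braids of orbits, as in \cite{gp, brandenbursky}.

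For homeomorphisms, the invariance of $\mu$ under the whole group cannot be dropped.
Calegari and Freedman \cite{cf} showed that every homeomorphism of the sphere of infinite order is distorted among all homeomorphisms.
On other surfaces, Militon \cite{militon} showed that distortion among all homeomorphisms isotopic to the identity is nearly equivalent to sublinear spreading in the universal cover.

As far as we know, the area-preserving problem had been answered only for special classes of homeomorphisms.
These include maps that spread linearly, such as maps with two distinct rotation vectors \cite{gk, militon}, and maps detected by a homogeneous quasimorphism, such as those of \cite{bhw, cghmss}.
Neither criterion applies to a map that is supported in a disk and conjugate to its inverse.

We have not treated generators in nontrivial mapping classes, but we expect:

\begin{conj}
If $\chi(S) < 0$, then the group of all $\mu$-preserving homeomorphisms of $S$ has no distorted elements.
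\end{conj}

\subsection{}

Several of our tools are borrowed.
The graph in Section \ref{sec:large} is modeled on the fine curve graph of Bowden, Hensel, and Webb \cite{bhw}.
We study it with the unicorn arcs of Hensel, Przytycki, and Webb \cite{hpw}, and with a version of the subsurface projections of Masur and Minsky \cite{mm2}.
Section \ref{sec:small} rests on the forcing theory of Le Calvez and Tal \cite{lt18, lt22}.
In particular, Lemma \ref{lem:rotation} is a variant of their continuity theorem for rotation numbers, which goes back to Handel, with a hypothesis on traces in place of zero entropy.

\section{Bridges}\label{sec:bridges}

Here we isolate the way in which area restricts a generator.
Until \S\ref{subsec:general}, the surface $S$ is closed and oriented.

\subsection{}

Give $S$ a metric of constant curvature, so that its universal cover $M$ is the unit sphere, the Euclidean plane, or the hyperbolic plane.
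Let $\Mhat = M$ in the first case and $\Mhat = M \cup \{\infty\}$ in the others.
Thus $\Mhat$ is always a sphere.
By a \dfemph{lift}, we mean a lift to $M$ of an element of $G$.
Every lift extends to $\Mhat$ and preserves the pullback of $\mu$, which we again call $\mu$.

A homeomorphism is \dfemph{$\epsilon$-small} iff it moves each point by at most $\epsilon$.
We always take $\epsilon$ below the injectivity radius of $S$.
For $f \in G$, let $|f|_\epsilon$ be the least number of $\epsilon$-small elements of $G$ with product $f$.
This is finite, because $G$ is connected in the uniform topology \cite{fathi}.
If $h$ is a lift of $f$ and $m = |f|_\epsilon$, then
\begin{equation}\label{eq:word}
Th = s_m \cdots s_1
\end{equation}
for some deck transformation $T$ and some $\epsilon$-small lifts $s_i$, which commute with the deck group.

We call $f$, and each of its lifts, \dfemph{slow} iff $|f^n|_\epsilon = o(n)$ for every $\epsilon$.
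Powers of slow elements are slow.
Distorted elements are slow, since $|\cdot|_\epsilon$ is subadditive and bounded on finite sets.

\subsection{}

Fix disjoint closed disks $D_1, \ldots, D_k \subset M$, where $k \geq 2$, and a finite set $Z \subset M$ disjoint from them.
A \dfemph{bridge} is an arc in $\Mhat \setminus Z$ that has its endpoints on two different disks and is otherwise disjoint from all of the disks.
Any arc in $\Mhat \setminus Z$ that meets two of the disks contains a bridge.
Two bridges are \dfemph{neighbors} iff their intersection is empty or connected.
A \dfemph{chain} of length $\ell$ is a sequence of $\ell + 1$ bridges, each a neighbor of the next.

By a \dfemph{segment}, we mean a geodesic segment in $M$, of length less than $\pi$ if $M$ is the sphere.
For a lift $g$, a bridge $e$ is \dfemph{$g$-straight} iff $g(e)$ is a segment.
Such bridges exist, and any two of them are neighbors.
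Replacing $g$ by $Tg$, for a deck transformation $T$, does not change which bridges are straight.

\begin{lem}\label{lem:chain}
For all $a > 0$, there is $\epsilon > 0$ with the following property.
For any disks and finite set as above with $\mu(D_1), \mu(D_2) \geq a$, any lift $g$, and any $\epsilon$-small lift $s$, every $g$-straight bridge is joined to every $sg$-straight bridge by a chain of length $4$.
\end{lem}

\begin{proof}
Since $S$ is compact and $\mu$ has no atoms, we can pick a small $\eta > 0$ such that closed balls of radius $3\eta$ have measure less than $a$.
Let $A_i = g(D_i)$.
Neither $A_1$ nor $A_2$ fits in such a ball.
On the sphere, this implies $d(A_1, A_2) < \pi - 3\eta$.

Pick interior points $y_i \in A_i$ with $d(y_1, y_2) < d(A_1, A_2) + \eta$.
After a perturbation, the segment $\beta = [y_1, y_2]$ misses $g(Z)$, and the segment $\beta' = [sy_1, sy_2]$ misses $sg(Z)$.
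The closed $\eta$-neighborhood $N$ of $\beta$ is a disk.
If $\epsilon$ is small enough in terms of $\eta$ alone, then $s^{-1}(\beta') \subset N$.
This follows from convexity of the metric in the planar cases, and from $d(y_1, y_2) < \pi - 2\eta$ on the sphere.

Suppose that $y \in A_1$ lies within $\eta$ of a point $b \in \beta$.
Then
\[
d(y_1, y_2) - \eta < d(y, y_2) \leq \eta + d(y_1, y_2) - d(y_1, b),
\]
so $d(y_1, y) \leq 3\eta$.
Therefore $A_1 \not\subset N$, and likewise $A_2 \not\subset N$.
So some arc joins $A_1$ to $A_2$ in the complement of $N \cup g(Z)$.
Let $e_2$ be a bridge in its preimage under $g$.
Choose bridges $e_1 \subset g^{-1}(\beta)$ and $e_3 \subset (sg)^{-1}(\beta')$.
Then $e_1$ is $g$-straight, $e_3$ is $sg$-straight, and $e_2$ is disjoint from both.
\end{proof}

\subsection{}\label{subsec:angle}

Let $z, z' \in M$ be distinct, and let $A = \Mhat \setminus \{z, z'\}$.
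Choose an angular coordinate $\theta : A \to \R/\Z$ whose zero set is the interior of a shortest geodesic from $z$ to $z'$.
For a path $c$ in $A$, let $\var(c) \in \R$ be the net change in $\theta$ along $c$.
If $c$ is a segment, then it meets the zero set in a connected set or not at all, so $|\var(c)| \leq 2$.

Suppose that a lift $h$ fixes $z$ and $z'$.
Choose an isotopy of $\Mhat$ from the identity to $h$ that fixes both points.
Let $\Delta_n(x)$ be the change in $\theta$ along the path of $x$ under $n$ runs of this isotopy.
If $c$ goes from $x_1$ to $x_2$, then
\begin{equation}\label{eq:var}
\var(h^n c) - \var(c) = \Delta_n(x_2) - \Delta_n(x_1).
\end{equation}
We say that $h$ \dfemph{twists} iff, for some such $z, z'$, there are disjoint closed disks $D_1, D_2 \subset M \setminus \{z, z'\}$ and $\kappa > 0$ such that $\Delta_n(x_2) - \Delta_n(x_1) \geq \kappa n$ on $D_1 \times D_2$ for all large $n$.

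\begin{prop}\label{prop:twist}
A lift that twists is not slow.
\end{prop}

\begin{proof}
Take $Z = \{z, z'\}$, and orient all bridges from $D_1$ to $D_2$.
Two neighboring bridges, closed up by arcs in $D_1$ and $D_2$, form a cycle that is homologous in $A$ to a sum of at most two simple loops.
A simple loop has $|\var| \leq 1$, and $\theta$ has a bounded branch on each disk.
So the values of $\var$ on neighbors differ by at most a constant $C$.

Let $e_0$ be straight for the identity, and let $e_n$ be $h^n$-straight.
Then $\var(e_0) \geq -2$, while \eqref{eq:var} gives $\var(e_n) \leq 2 - \kappa n$ for large $n$.
Take $\epsilon$ from Lemma \ref{lem:chain}, and let $f \in G$ be the element covered by $h$.
By \eqref{eq:word}, a chain of length at most $4|f^n|_\epsilon + 1$ joins $e_0$ to $e_n$.
Hence $\kappa n - 4 \leq C(4|f^n|_\epsilon + 1)$.
\end{proof}

\section{Braids of Large Trace}\label{sec:large}

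\subsection{}\label{subsec:trace}

Let $h$ be an orientation-preserving homeomorphism of $\Mhat$ that fixes each point of a set $P = \{p_1, p_2, p_3, p_4\}$.
If we regard one of these points as lying at infinity, then the others trace out a pure $3$-strand braid, well defined up to full twists.
The Burau representation at $t = -1$ turns it into an element of $\SL_2(\Z)/\{\pm 1\}$.
We write $\tr(h, P)$ for the absolute value of its trace.

We recall two standard descriptions.
First, the pure mapping class group of $(\Mhat, P)$ is identified in this way with the level-$2$ congruence subgroup, modulo $\pm 1$, acting on the slopes of curves.
Second, it is identified by point-pushing with the fundamental group of $\Mhat \setminus \{p_1, p_2, p_3\}$.
Here the class of $h$ is the loop traced by $p_4$ under an isotopy that fixes the other three points.
We have $\tr(h, P) \leq 2$ if and only if this loop is freely homotopic to a power, possibly trivial, of a loop around one puncture.

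This section proves:

\begin{prop}\label{prop:large}
If $h$ is a lift and $\tr(h, P) > 2$ for some set $P \subset \Mhat$ of four fixed points, then $h$ is not slow, provided that $h$ commutes with the deck group.
\end{prop}

We may assume that $P \subset M$.
For if $p_4 = \infty$, then the deck translates of $p_1$ are fixed points that accumulate at $p_4$.
Those close to $p_4$ trace out loops freely homotopic to that of $p_4$, so one of them can replace it.

\subsection{}

Let $\mathcal{A}$ be the graph whose vertices are the topological arcs in $\Mhat$ that join two points of $P$ and miss the other two.
We do not pass to isotopy classes.
Two arcs are adjacent iff their interiors are disjoint.
In this section, $d$ denotes the metric on $\mathcal{A}$.

We will often use the following observation:
\begin{itemize}
\item[$(*)$] If two vertices lie in a finite embedded graph with at most two independent cycles, then their distance is at most $2$.
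\end{itemize}
Indeed, the graph has at most three complementary regions.
So two points of $P$ lie in, or are accessible from, the same region.

A \dfemph{unicorn} of $\alpha, \beta \in \mathcal{A}$ is a vertex of the form $\alpha' \cup \beta'$, where $\alpha' \subset \alpha$ and $\beta' \subset \beta$ are arcs that meet only at a common endpoint.
Let $U(\alpha, \beta)$ consist of $\alpha$, $\beta$, and their unicorns.
If $d(\alpha, \beta) \leq 1$, then $U(\alpha, \beta) = \{\alpha, \beta\}$.

\begin{lem}\label{lem:hyperbolic}
The graph $\mathcal{A}$ is connected and Gromov hyperbolic.
There is $K$ such that every geodesic from $\alpha$ to $\beta$ stays within $K$ of $U(\alpha, \beta)$.
\end{lem}

\begin{proof}
We claim that for any vertex $\zeta$, each unicorn $\gamma = \alpha' \cup \beta'$ lies within $5$ of $U(\alpha, \zeta) \cup U(\zeta, \beta)$.
Suppose first that $\zeta$ has an endpoint off $\gamma$.
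Unless $\zeta$ is adjacent to $\gamma$, we can follow it from that endpoint to its first meeting with $\gamma$, then turn along $\alpha'$ or $\beta'$ toward $P$.
This gives a unicorn of $\alpha, \zeta$ or of $\zeta, \beta$ whose union with $\gamma$ is a tree.
By $(*)$, the claim holds in this case with $2$ in place of $5$.

If $\zeta$ has the same endpoints as $\gamma$, then choose an adjacent vertex $\zeta'$ joining the other two points.
By the first case, $\gamma$ is within $2$ of some $\gamma'$ in, say, $U(\alpha, \zeta')$, that shares an endpoint with $\zeta'$.
By the first case again, $\gamma'$ is within $2$ of $U(\alpha, \zeta) \cup \{\zeta'\}$.
The claim follows.

Next, suppose that $\alpha \cap \beta$ is finite.
We show that $U(\alpha, \beta)$ is connected by jumps of length at most $2$.
If $d(\alpha, \beta) > 1$, then a unicorn exists, so it is enough to join any unicorn $\gamma = \alpha' \cup \beta'$ to $\alpha$, and by symmetry to $\beta$.
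If $\alpha$ misses the interior of $\beta'$, then $(*)$ gives $d(\alpha, \gamma) \leq 2$.
Otherwise, extend $\alpha'$ along $\alpha$ until it next meets $\beta'$, and shorten $\beta'$ to match.
The new unicorn is within $2$ of $\gamma$ by $(*)$, and we induct on $|\alpha \cap \beta'|$.

Arcs do not separate the sphere, so any $\alpha, \beta$ are adjacent to polygonal vertices $\alpha^\circ, \beta^\circ$ with finite intersection.
By the claim, $U(\alpha, \beta)$ and $U(\alpha^\circ, \beta^\circ)$ are at Hausdorff distance at most $12$.
So the $13$-neighborhoods of the sets $U(\alpha, \beta)$ span connected subgraphs.
These subgraphs form uniformly slim triangles, and have bounded diameter when $d(\alpha, \beta) \leq 1$.
By \cite[Prop.\ 3.1]{bowditch}, a graph with such a family of subgraphs is hyperbolic, and its geodesics are uniformly close to them.
\end{proof}

\subsection{}

Fix disjoint vertices $\alpha$, from $p_1$ to $p_2$, and $\alpha^*$, from $p_3$ to $p_4$.
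Let $\alpha_j = h^j(\alpha)$.
Adjacent vertices of $\mathcal{A}$ have slopes at distance at most $2$ in the Farey graph.
A matrix with $|{\tr}| > 2$ has positive translation length on the Farey graph \cite{mm1}.
Therefore $j \mapsto \alpha_j$ is a quasigeodesic in $\mathcal{A}$.

A \dfemph{height} of a vertex $\gamma$ is an integer $H(\gamma) = j$ that minimizes $d(\gamma, \alpha_j)$.
By the standard properties of projection to a quasigeodesic in a hyperbolic space, there is an integer $R > 0$ such that, for all choices of heights:
\begin{enumerate}
\item $|H(\gamma) - H(\gamma')| \leq R\, d(\gamma, \gamma') + R$.
\item If $H(\gamma) + R \leq j \leq H(\gamma') - R$, then every geodesic from $\gamma$ to $\gamma'$ passes within $R$ of $\alpha_j$.
\end{enumerate}
We now show that a single bridge inside an arc is enough to tell a very high arc from a very low one.
Here we take $Z = \emptyset$.

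\begin{lem}\label{lem:height}
There are an integer $L > 0$ and disjoint closed disks $D_i \subset M$ around the points $p_i$ with the following property.
If $H(\gamma) \geq L + R$ and $H(\gamma') \leq -L - R$, then no chain of length $4$ joins a bridge in $\gamma$ to a bridge in $\gamma'$.
\end{lem}

\begin{proof}
Let $C = R(2R + 2K + 5)$, and pick $L$ with $2L - 2C > 9R$.
Take round disks $D_i$ centered at the $p_i$, so small that for $|j| \leq L$, the arc $\alpha_j$ misses $D_3 \cup D_4$ and the arc $h^j(\alpha^*)$ misses $D_1 \cup D_2$.

Adding two radii to a bridge $e$ gives a vertex $\hat{e} \in \mathcal{A}$.
By $(*)$, neighbors give vertices at distance at most $2$.
For each vertex $\nu$, choose a bridge in $\nu$ and let $\sigma(\nu)$ be the resulting vertex.
Then $\sigma$ is $2$-Lipschitz.
Also, $d(\sigma(\alpha_j), \alpha_j) \leq 2$ for $|j| \leq L$, since both arcs miss $h^j(\alpha^*)$.

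Let $e$ be a bridge in $\gamma$.
We claim that $H(\hat{e}) \geq L - C$.
We may assume that $H(\hat{e}) \leq L - R$.
Then, by (2) and Lemma \ref{lem:hyperbolic}, some $\nu \in U(\hat{e}, \gamma)$ lies within $R + K$ of $\alpha_L$.
Outside the disks, $\nu$ is contained in $\gamma$.
So every bridge in $\nu$ is a bridge in $\gamma$, hence a neighbor of $e$.
Thus
\[
d(\hat{e}, \alpha_L) \leq d(\hat{e}, \sigma(\nu)) + d(\sigma(\nu), \sigma(\alpha_L)) + 2 \leq 2R + 2K + 4,
\]
and (1) gives the claim.

In the same way, $H(\hat{e}') \leq -L + C$ for every bridge $e'$ in $\gamma'$.
Now (1) gives $d(\hat{e}, \hat{e}') > 8$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:large}]
Take $L$ and the $D_i$ from Lemma \ref{lem:height}, and $\epsilon$ from Lemma \ref{lem:chain} for $a = \min_i \mu(D_i)$.
For a lift $g$, let $\gamma_g \in \mathcal{A}$ be the preimage under $g$ of the segment between any closest pair of points in $g(P)$.
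Every bridge in $\gamma_g$ is $g$-straight, whichever disks we use.

We claim that $|H(\gamma_g) - H(\gamma_{sg})| < 2(L + R)$ for every $\epsilon$-small lift $s$.
Otherwise, there is an integer $t$ such that one height is at least $t + L + R$ and the other is at most $t - L - R$.
Consider bridges for the disks $h^t(D_i)$.
These disks still have measure at least $a$, so Lemma \ref{lem:chain} joins a bridge in $\gamma_g$ to a bridge in $\gamma_{sg}$ by a chain of length $4$.
Applying $h^{-t}$, we contradict Lemma \ref{lem:height}.

For $g = Th^n$, with $T$ a deck transformation, we can take $\gamma_g = h^{-n}(\gamma_{\mathrm{id}})$, with height $H(\gamma_{\mathrm{id}}) - n$.
If $h$ covers $f$, then \eqref{eq:word} gives $n \leq 2(L + R)|f^n|_\epsilon$.
\end{proof}

\section{Homeomorphisms with Only Small Traces}\label{sec:small}

\subsection{}

An orientation-preserving homeomorphism $h$ of $\Mhat$ \dfemph{has small traces} iff $\tr(h^k, P) \leq 2$ for all $k > 0$ and all sets $P$ of four fixed points of $h^k$.
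This property passes to powers.
Our aim is now:

\begin{prop}\label{prop:small}
Let $h \neq \mathrm{id}$ be a lift that commutes with the deck group and has small traces.
If $S$ is the sphere, suppose that $h$ has at least three fixed points.
Otherwise, suppose that
\begin{equation}\label{eq:sublinear}
\sup_{x \in M} d(h^n x, x) = o(n).
\end{equation}
Then some power of $h$ twists.
\end{prop}

\subsection{}

We first recall the theory of transverse trajectories, following \cite{lt18}.
Let $I$ be an isotopy of an oriented surface from the identity to $h$.
Let $\fix(I)$ be the set of points that stay fixed throughout, and let $\dom(I)$ be its complement.
The isotopy is \dfemph{maximal} iff no fixed point of $h$ in $\dom(I)$ traces a loop that is contractible in $\dom(I)$.
Every $I$ is homotopic rel $\fix(I)$ to a maximal isotopy \cite{bcl}.

If $I$ is maximal, then $\dom(I)$ carries an oriented topological foliation such that the path of each point is homotopic in $\dom(I)$, rel endpoints, to a positively transverse path \cite{lc05}.
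We always fix such a foliation.
Concatenating these paths along a whole orbit gives its \dfemph{trajectory}.
In the universal cover of a component of $\dom(I)$, each leaf is a separating line, which a transverse path meets at most once.

Two transverse paths \dfemph{cross} iff they intersect $\mathcal{F}$-transversally in the sense of \cite{lt18}.
This means that they have lifts that meet a common leaf $\phi$, earlier leaves $\phi_1^-, \phi_2^-$, and later leaves $\phi_1^+, \phi_2^+$, subject to two conditions.
In each triple $\phi, \phi_1^\pm, \phi_2^\pm$, no leaf separates the other two.
And as seen from $\phi$, the order of $\phi_1^-, \phi_2^-$ is opposite to that of $\phi_1^+, \phi_2^+$.
Such lifts share a leaf, but do not meet the same set of leaves.

A point is \dfemph{birecurrent} iff it is recurrent in both directions of time.

\begin{thm}[Le Calvez--Tal]\label{thm:lt}
Let $I$ be a maximal isotopy.
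\begin{enumerate}
\item If the trajectories of two birecurrent points, possibly equal, cross, then the trajectory of some periodic point crosses itself.
\item On the sphere, if the trajectory of a birecurrent point does not cross itself, then each of its lifts meets the same leaves as a lift of some simple transverse loop.
\end{enumerate}
\end{thm}

Part (1) combines Lemma 30 and Proposition 26 of \cite{lt18}.
Part (2) is Proposition 2 there.

\subsection{}\label{subsec:winding}

In this subsection and the next, $h$ is any homeomorphism of $\Mhat$ with small traces, and $I$ is a maximal isotopy to $h$ with $|\fix(I)| \geq 2$.

One period of a periodic trajectory is a transverse loop $\Gamma$.
We perturb it to have finitely many self-intersections.
Let $\delta$ be its winding number, a bounded function on $\Mhat \setminus \Gamma$ defined up to a constant.
With the right sign, $\delta$ increases by $1$ each time a leaf passes through $\Gamma$.
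So $\Gamma$ misses the closed leaves, and $\delta$ is eventually constant along each half of any other leaf.

Each of these eventual values is taken by $\delta$ on $\fix(I)$.
Indeed, by Poincar\'e--Bendixson, a half-leaf accumulates on a point of $\fix(I)$ or on a closed leaf, and both sides of a closed leaf meet $\fix(I)$.
In particular, $\delta$ is not constant on $\fix(I)$.

\begin{lem}\label{lem:nocross}
No two trajectories of birecurrent points cross, and none crosses itself.
\end{lem}

\begin{proof}
By Theorem \ref{thm:lt}(1), it is enough to treat the loop $\Gamma$ of a point $z$ of period $k$.
If $\delta$ took distinct values at three points $p_1, p_2, p_3 \in \fix(I)$, then $\Gamma$ would not be a power of a peripheral loop in their complement.
By \S\ref{subsec:trace}, this would give $\tr(h^k, \{p_1, p_2, p_3, z\}) > 2$.
So $\delta$ takes exactly two values on $\fix(I)$.
Hence all leaves that meet $\Gamma$ do so the same number of times.

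Consider two lifts of $\Gamma$.
The set of times at which the first lies on a leaf met by the second is open.
It is also closed.
To see this, take a leaf that meets $\Gamma$, and a thin flow box around a compact piece of it containing all of its meetings with $\Gamma$.
Since the number of meetings is constant, the box contains all meetings of the nearby leaves with $\Gamma$ as well.
So two lifts that share one leaf share all of their leaves, and cannot cross.
\end{proof}

If $y$ and $h^k(y)$ lie in an open disk $U \subset \dom(I)$, where $k > 0$, then the path of $y$ up to time $k$ can be closed within $U$.
We call the result a \dfemph{return loop}.
A transverse path \dfemph{circles} a simple transverse loop $\lambda$ iff one of its lifts meets leaves $\phi$ and $\tau\phi$, where $\phi$ meets a lift of $\lambda$ and $\tau$ generates the stabilizer of that lift.
In this case, it meets every leaf that $\lambda$ meets.

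\begin{lem}\label{lem:return}
Let $x \in \dom(I)$ be birecurrent.
There are a simple transverse loop $\lambda$, an open disk $U \ni x$, and an integer $N$ such that:
\begin{enumerate}
\item The trajectory of each point of $U$ circles $\lambda$ between times $-N$ and $N$.
\item Each return loop of a birecurrent point of $U$ is freely homotopic in $\dom(I)$ to a positive power of $\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
Work in the universal cover, with the lift $\tilde{h}$ given by $I$.
By Lemma \ref{lem:nocross} and Theorem \ref{thm:lt}(2), the trajectory of $\tilde{x}$ meets the same leaves as a lift of a simple transverse loop $\lambda$.
These leaves form a band $B$, whose leaf space is a line, translated by the deck transformation $\tau$ that corresponds to $\lambda$.
Since $\lambda$ separates the sphere, it meets each leaf at most once.
So the translates of $B$ by deck transformations outside $\langle \tau \rangle$ are disjoint from $B$.

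Fix a leaf $\phi \subset B$.
Choose $N$ and a small disk $\tilde{U} \subset B$ around $\tilde{x}$, so that both $\phi$ and $\tau\phi$ separate $\tilde{h}^{-N}(\tilde{U})$ from $\tilde{h}^N(\tilde{U})$.
This gives (1).
Shrinking $\tilde{U}$, we can also ensure that $\tilde{h}(\tilde{U})$ lies in $B$, strictly ahead of $\tilde{U}$ in the leaf space.

Let $\tilde{y} \in \tilde{U}$ lie over a birecurrent point, and let $B'$ be its band.
Both $B'$ and $\tau B'$ contain $\tau\phi$, so they are equal.
Then $B'$ and $B$ are both the union of the $\tau$-translates of the interval of leaves from $\phi$ to $\tau\phi$.
So the orbit of $\tilde{y}$ stays in $B$ and moves forward.
At positive times, the only translates of $\tilde{U}$ that it can visit are the $\tau^j \tilde{U}$ with $j > 0$.
\end{proof}

\subsection{}

Suppose that $h$ fixes $z, z' \in M$, and define $A$ and $\Delta_n$ as in \S\ref{subsec:angle}.
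For a birecurrent point $y \in A$, let $\rho(y) \subseteq [-\infty, \infty]$ be the set of limits of $\Delta_{k_i}(y)/k_i$.
Here we run over sequences $k_i > 0$ such that $h^{k_i}(y) \to y$ and each positive integer divides almost all of the $k_i$.
This set is nonempty, since a recurrent point is recurrent for all powers.
It is constant along orbits, and is multiplied by $n$ when we replace $h$ by $h^n$.

For a reduced fraction $r = a/b$, let $I_r$ be the isotopy to $h^b$ given by $b$ runs of the chosen isotopy, followed by $-a$ full turns of $A$.

\begin{lem}\label{lem:rotation}
Let $J \subset \R$ be a compact interval.
\begin{enumerate}
\item If $x \in A$ is birecurrent and $\rho(x)$ is a single interior point of $J$, then $\rho(y) \subseteq J$ for all birecurrent $y$ in an invariant open neighborhood of $x$.
\item Let $O$ be an invariant open set with compact closure in $A$. Suppose that birecurrent points are dense in $O$, and all satisfy $\rho(y) \subseteq J$. Then the distance from $\Delta_n/n$ to $J$ tends to $0$ uniformly on $O$.
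\end{enumerate}
\end{lem}

\begin{proof}
For (1), take a rational $r \in J$ below $\rho(x)$.
Homotope $I_r$ to a maximal isotopy.
Its domain contains $x$, because $\rho(x) \neq \{r\}$.
Apply Lemma \ref{lem:return} to this isotopy.
Some return loop of $x$ has $\var > 0$, so $\var(\lambda) > 0$.
Then all return loops of birecurrent points $y \in U$ have $\var > 0$, which gives $\rho(y) \subseteq [r, \infty]$.
Argue likewise from above, then take the union of the iterates of the resulting neighborhood.

If (2) fails, then some ergodic measure on the closure of $O$ gives $\Delta_1$ a mean outside $J$.
A typical point $x$ for this measure is birecurrent, and $\rho(x)$ consists of that mean.
By (1), the birecurrent points near $x$ have $\rho$ disjoint from $J$.
But some of them lie in $O$.
\end{proof}

\subsection{}

From here on, $h$ is as in Proposition \ref{prop:small}, and covers $f \in G$.
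If $S$ is the sphere, let $I$ be a maximal isotopy to $h$ that fixes at least three points.
Otherwise, take a maximal isotopy to $f$ whose lift ends at $h$, and lift its foliation too.
Let $I$ be the lifted isotopy, extended to $\Mhat$.
It is maximal, and fixes $\infty$.

In positive genus, $M$ has infinite measure, so the next lemma needs proof.

\begin{lem}\label{lem:recurrence}
Every periodic point in $\dom(I)$ has a neighborhood in which the birecurrent points of $h$ are dense.
\end{lem}

\begin{proof}
On the sphere, this is Poincar\'e recurrence, so assume that the genus is positive.
First note that no birecurrent trajectory of $f$ crosses itself in $S$.
Otherwise a periodic one would, by Theorem \ref{thm:lt}(1).
By \eqref{eq:sublinear}, periodic points of $f$ lift to periodic points of $h$, and we would contradict Lemma \ref{lem:nocross}.

Apply Lemma \ref{lem:return} to the given point to get $\lambda$ and $U$.
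By the Baire category theorem, it is enough to show that $U$ contains no wandering open set.
Suppose that it does, and pick $y$ in that set lying over a birecurrent point of $f$.
In each direction of time, the orbit of $y$ visits $T(U)$ for infinitely many deck transformations $T$ of $M \to S$.

Let $E \subset M$ be the closed disk bounded by $\lambda$.
It meets $\fix(I)$, since $\lambda$ is transverse.
The leaves that meet $\lambda$ form an open annulus $W$ with core $\lambda$.
Every other leaf lies either inside or outside $E$.
If $T(E) \cap E = \emptyset$, then $T(\lambda) \not\subset W$, because $T(\lambda)$ encloses a point of $\fix(I)$ that $\lambda$ does not.
So $T(\lambda)$ meets an outside leaf, as does any path that circles $T(\lambda)$.
Thus the trajectory of $y$ meets outside leaves at arbitrarily early and arbitrarily late times.

Consider the maximal passage through $W$ in which this trajectory circles $\lambda$.
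It begins and ends on boundary leaves of $W$.
Lift it to the band $B$ from the proof of Lemma \ref{lem:return}.
Its interval of leaves is longer than one period of $\tau$.

If it enters and leaves on the same side, then its entry and exit leaves alternate along that side with those of its $\tau$-translate.
So these two lifts cross.
If it enters and leaves on opposite sides, then the trajectory must also pass through $W$ in the reverse direction at some other time.
Lift that passage so that it shares a leaf with the first.
These lifts enter $B$ on opposite sides and exchange sides, so they cross.
Either way, a birecurrent trajectory of $f$ crosses itself.
\end{proof}

\begin{lem}\label{lem:periodic}
There are $p, q \in \fix(I) \cap M$ and $c > 0$ such that, for every reduced fraction $r = a/b \in (0, c)$, some point $z_r \in \dom(I)$ satisfies $h^b(z_r) = z_r$ and $\Delta_b(z_r) = a$ in the annulus $\Mhat \setminus \{p, q\}$.
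\end{lem}

\begin{proof}
In positive genus, \eqref{eq:sublinear} shows that $\mu$ has rotation vector zero, so $f$ is a Hamiltonian homeomorphism in the sense of \cite{lc06}.
That paper proves that a nontrivial Hamiltonian homeomorphism, with at least three fixed points if $S$ is the sphere, has a periodic point that is not fixed.
So $h$ has a periodic point $z \in \dom(I)$.

By \S\ref{subsec:winding}, the winding number of its loop differs at two points $p, q \in \fix(I)$.
In positive genus, the deck translates of a point of $\fix(I) \cap M$ accumulate at $\infty$, so we can take $p, q \in M$.
In all cases, there is a third point $o \in \fix(I)$.
Orient $\theta$ so that $\rho(z) = \{c\}$ with $c > 0$.
We have $\rho(o) = \{0\}$.

The rest is the foliation proof of the Poincar\'e--Birkhoff theorem.
If $z_r$ does not exist, then $I_r$ is maximal, with $\fix(I_r) = \{p, q\}$.
Its foliation has no closed leaf: such a leaf would bound a closed disk of finite measure that $h^b$ or $h^{-b}$ maps into its own interior.
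So each half-leaf accumulates on $p$ or $q$.
Under $I_r$, the loops of $z$ and $o$ wind around the annulus in opposite directions.
Along a leaf that meets the first loop, the first winding number increases from one end to the other.
Then the second must decrease, which is impossible.
\end{proof}

\subsection{}

It remains to find two open sets that rotate at different speeds and keep away from the ends of their annulus.

\begin{proof}[Proof of Proposition \ref{prop:small}]
Work in the annulus $A$ of Lemma \ref{lem:periodic}.
Choose reduced fractions $r_i = a_i/b_i \in (0, c)$, for $1 \leq i \leq 7$, whose denominators are strictly increasing powers of $2$.
Let $z_i = z_{r_i}$, and choose disjoint compact intervals $J_i$ with $r_i$ in their interiors.
By Lemmas \ref{lem:rotation}(1) and \ref{lem:recurrence}, each $z_i$ has an invariant open neighborhood $O_i \subset A$ in which birecurrent points are dense and have $\rho \subseteq J_i$.
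The $O_i$ are therefore disjoint.
Let $V_i$ be the component of $O_i$ that contains $z_i$.
For $i \geq 4$, let $g_i = h^{b_i/2}$, so that $g_i^2(V_i) = V_i$.

Suppose first that $g_i(V_i) = V_i$ for all $i \geq 4$.
Join $z_i$ to $g_i(z_i)$ by a path in $V_i$, and follow it by its image under $g_i$.
By \eqref{eq:var}, this loop has $\var \equiv a_i \pmod{2}$, and $a_i$ is odd.
So $V_i$ contains a simple loop that is essential in $A$.
These four simple loops are disjoint, hence nested.
The two sets $V_i$ that contain the middle loops lie in the compact annulus between the outer loops.
Applying Lemma \ref{lem:rotation}(2) to these two sets shows that $h^{b_7}$ twists.

Now suppose that $g_i(V_i) \neq V_i$ for some $i \geq 4$.
Put $g = g_i$ and $x = z_i$.
Then $g$ fixes $z_1, z_2, z_3$ and swaps $x$ with $g(x)$.
These five points have disjoint $g^2$-invariant open neighborhoods, in which birecurrent points are dense.
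In the plane $\Mhat \setminus \{z_1\}$, run an isotopy from the identity to $g$ twice, and let $\lk$ denote the resulting linking numbers.
Then $\lk(z_2, z_3)$ is even and $\lk(x, g(x))$ is odd.
So one of the equalities
\[
\lk(z_2, z_3) = \lk(z_2, x), \qquad \lk(x, z_2) = \lk(x, g(x))
\]
fails.
Thus there are three of our points $u, v, v'$ such that $v$ and $v'$ have different rotation numbers under $g^2$ in the annulus $\Mhat \setminus \{z_1, u\}$.
The closures of their neighborhoods miss $z_1$ and $u$.
By Lemma \ref{lem:rotation}(1) in this annulus, we can shrink the two neighborhoods so that $\rho$ takes values in disjoint intervals on them.
Then Lemma \ref{lem:rotation}(2) shows that $g^2$ twists.
\end{proof}

\section{Conclusion}

\subsection{}

We can now state the stronger form of Theorem \ref{thm:main}.

\begin{thm}\label{thm:quantitative}
Let $S$ be closed and oriented.
If $f \in G$ has infinite order and more than $\chi(S)$ periodic points, then there are $\epsilon, \kappa > 0$ such that
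\[
|f^n|_\epsilon \geq \kappa n \quad\text{for all $n > 0$}.
\]
\end{thm}

\begin{proof}
By subadditivity, it is enough to show that $f$ is not slow.
Suppose that it is.
After passing to a power, $f$ has three fixed points if $S$ is the sphere, and one if $S$ is the torus.
Let $h$ be a lift that commutes with the deck group.
On the torus, choose it to have a fixed point.

In positive genus, $h$ satisfies \eqref{eq:sublinear}.
Indeed, by \eqref{eq:word}, some $Th^n$ commutes with the deck group and moves each point by at most $\epsilon|f^n|_\epsilon$.
In genus at least $2$, the deck group has trivial center, so $T = \mathrm{id}$.
On the torus, evaluating at the fixed point shows that $T$ is a translation of length at most $\epsilon|f^n|_\epsilon$.

All powers of $h$ are slow, so $h$ has small traces by Proposition \ref{prop:large}.
By Proposition \ref{prop:small}, some power of $h$ twists.
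This contradicts Proposition \ref{prop:twist}.
\end{proof}

The bound on periodic points is sharp for this statement.
Irrational rotations of the sphere and the torus have exactly $\chi(S)$ periodic points.
They lie in compact connected groups of isometries, on which $|\cdot|_\epsilon$ is bounded.

\subsection{}\label{subsec:general}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For closed oriented surfaces, this follows from Theorem \ref{thm:quantitative}.
In general, pass to the orientation cover if $S$ is not orientable, then double along the boundary if there is one.
Each step embeds $G$ in the corresponding group for the new surface, so it carries distorted elements to distorted elements.
Each step doubles $\chi$.
The first also doubles the number of periodic points.
The second does not decrease that number, which suffices unless we are doubling a disk.
In that case, Poincar\'e recurrence and Brouwer's plane translation theorem give an interior fixed point.
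So two periodic points in the disk give at least three in its double.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The first two claims are cases of Theorem \ref{thm:main}.
For the last, recall that a finitely generated nilpotent group that is not virtually abelian has a distorted element, as does $BS(m, n)$ when $|m| \neq |n|$.
\end{proof}

\begin{thebibliography}{CGHMSS}

\bibitem[BCL]{bcl}
F.~B\'eguin, S.~Crovisier, F.~Le~Roux.
Fixed point sets of isotopies on surfaces.
\emph{J. Eur. Math. Soc.} \textbf{22} (2020).

\bibitem[BHW]{bhw}
J.~Bowden, S.~Hensel, R.~Webb.
Quasi-morphisms on surface diffeomorphism groups.
\emph{J. Amer. Math. Soc.} \textbf{35} (2022).

\bibitem[Bo]{bowditch}
B.~Bowditch.
Uniform hyperbolicity of the curve graphs.
\emph{Pacific J. Math.} \textbf{269} (2014).

\bibitem[Br]{brandenbursky}
M.~Brandenbursky.
Bounded classes, entropy and $L^p$-geometry of area-preserving diffeomorphism groups.
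arXiv:2612.00317.

\bibitem[CF]{cf}
D.~Calegari, M.~Freedman.
Distortion in transformation groups.
\emph{Geom. Topol.} \textbf{10} (2006).

\bibitem[CGHMSS]{cghmss}
D.~Cristofaro-Gardiner, V.~Humili\`ere, C.~Y.~Mak, S.~Seyfaddini, I.~Smith.
Quantitative Heegaard Floer cohomology and the Calabi invariant.
\emph{Forum Math. Pi} \textbf{10} (2022).

\bibitem[Fa]{fathi}
A.~Fathi.
Structure of the group of homeomorphisms preserving a good measure on a compact manifold.
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{13} (1980).

\bibitem[FH]{fh}
J.~Franks, M.~Handel.
Distortion elements in group actions on surfaces.
\emph{Duke Math. J.} \textbf{131} (2006).

\bibitem[GK]{gk}
\'S.~Gal, J.~K\c{e}dra.
On distortion in groups of homeomorphisms.
\emph{J. Mod. Dyn.} \textbf{5} (2011).

\bibitem[GP]{gp}
J.-M.~Gambaudo, \'E.~P\'ecou.
Dynamical cocycles with values in the Artin braid group.
\emph{Ergodic Theory Dynam. Systems} \textbf{19} (1999).

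\bibitem[HPW]{hpw}
S.~Hensel, P.~Przytycki, R.~Webb.
$1$-slim triangles and uniform hyperbolicity for arc graphs and curve graphs.
\emph{J. Eur. Math. Soc.} \textbf{17} (2015).

\bibitem[L1]{lc05}
P.~Le~Calvez.
Une version feuillet\'ee \'equivariante du th\'eor\`eme de translation de Brouwer.
\emph{Publ. Math. IH\'ES} \textbf{102} (2005).

\bibitem[L2]{lc06}
P.~Le~Calvez.
Periodic orbits of Hamiltonian homeomorphisms of surfaces.
\emph{Duke Math. J.} \textbf{133} (2006).

\bibitem[LT1]{lt18}
P.~Le~Calvez, F.~A.~Tal.
Forcing theory for transverse trajectories of surface homeomorphisms.
\emph{Invent. Math.} \textbf{212} (2018).

\bibitem[LT2]{lt22}
P.~Le~Calvez, F.~A.~Tal.
Topological horseshoes for surface homeomorphisms.
\emph{Duke Math. J.} \textbf{171} (2022).

\bibitem[MM1]{mm1}
H.~Masur, Y.~Minsky.
Geometry of the complex of curves I: Hyperbolicity.
\emph{Invent. Math.} \textbf{138} (1999).

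\bibitem[MM2]{mm2}
H.~Masur, Y.~Minsky.
Geometry of the complex of curves II: Hierarchical structure.
\emph{Geom. Funct. Anal.} \textbf{10} (2000).

\bibitem[Mi]{militon}
E.~Militon.
Distortion elements for surface homeomorphisms.
\emph{Geom. Topol.} \textbf{18} (2014).

\bibitem[P]{polterovich}
L.~Polterovich.
Growth of maps, distortion in groups and symplectic geometry.
\emph{Invent. Math.} \textbf{150} (2002).

\bibitem[RT]{rt}
L.~Robitaille, M.-T.~Q.~Trinh.
Simple braids tend toward positive entropy.
arXiv:2312.00753.

\end{thebibliography}

\end{document}
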